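\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}[section]
\newtheorem{fact}{Fact}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dd}{\mathfrak{d}}
\begin{document}

\title{Universality for Circle Maps with a Critical Point of Infinite Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that circle homeomorphisms with an exponentially flat critical point and a given quadratic irrational rotation number form one universality class. Their renormalizations at the critical value converge, and the limit does not depend on the form of the singularity. For the golden mean, the scaling factor is the limit of the scaling factors of finite order.
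\end{abstract}

\section{Introduction}

\subsection{Critical points of infinite order.}
Universal scaling for circle homeomorphisms with a critical point was discovered in~\cite{FKS} and~\cite{ORSS}. The small-scale geometry of the critical orbit was found to depend only on the rotation number and on the order $\ell$ of the critical point. For odd integer $\ell$ this is now a theorem, see~\cite{dF}, \cite{dFdM}, \cite{Ya} and~\cite{GMM}. Gorbovickis and Yampolsky~\cite{GY} extended it to orders close to odd integers. In all of these works the critical point is non-flat.

Numerical experiments~\cite{DKB} indicated that the golden mean scaling factor, measured at the critical value, has a finite limit $\tau=-3.71\ldots$ as $\ell\to\infty$. Levin and \'Swi\c{a}tek~\cite{LS} proved that the limit exists, and that the fixed points of renormalization converge to one particular map with a flat critical point. This leaves open whether there is a universality class of infinite order. Does a map which looks like $\pm\exp(-1/|x|)$ near its critical point obey a scaling law at all? If it does, is the law the same as for $\pm\exp(-1/|x|^{5})$ or $\pm\exp(-e^{1/|x|})$? We show that the answer to both questions is yes.

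The usual tools do not apply. The maps have no holomorphic extension near the critical point, and their distortion of cross-ratios there is unbounded. Even Denjoy's theorem is delicate: it holds for certain symmetric flat points~\cite{Yo} and fails for other flat points~\cite{Ha}. To our knowledge, convergence of renormalizations has not been proved before for any general class of circle homeomorphisms with a flat critical point.

\subsection{Statement of the results.}

\paragraph{Outline of the argument.}
We first obtain real bounds at the critical value. Next we show that two maps with the \emph{same} singularity have the same scalings. The tool is a non-negative energy of approximate conjugacies, which is dissipated when a conjugacy is pulled back through the critical point. We apply this to two return maps of a single map and conclude that every limit of its renormalizations is self-similar. Self-similarity forces the limit to have a singularity of the form $\exp(-A/x^2)$, whatever the original one was. So the comparison can be used a second time, now between two limits, and shows that they are equal.

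The energy is a regularized form of Bonahon's intersection number of Liouville currents~\cite{Bo}, and its positivity is analogous to an inequality of Thurston, see~\cite{Wo}. A related cocycle was used by Navas~\cite{Na}. The real bounds rely on cross-ratios and the shortest interval argument, as in~\cite{Yo} and~\cite{Sw}. The description of a flat point through an associated parabolic map comes from~\cite{EW} and~\cite{LS}.

\paragraph{The class of maps.}
We write $S$ for the Schwarzian derivative.

\begin{defi}\label{def:F}
The class $\cF$ consists of orientation-preserving circle homeomorphisms $f$ which are $C^3$ diffeomorphisms off one point $c$ and satisfy
\[ y^2\,Sf^{-1}(y)=\frac12+O\Big(\frac1{\log^2|y|}\Big)\qquad (y\to0) \]
in a coordinate in which $f(c)=0$.
\end{defi}

For a critical point of order $\ell$ the left-hand side tends to $(1-\ell^{-2})/2$. The condition holds if, on each side of $c=0$, the function $|f(x)|$ equals $|x|^b\exp(-A|x|^{-a})$ with $a,A>0$, or $\exp(-e^{1/|x|})$. The two sides need not be related.

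\paragraph{Renormalization.}
Lift $f$ to $\RR$ and suppose that its rotation number $\rho$ is irrational. On the group $\Gamma=\ZZ\rho+\ZZ$ define
\[ \varphi(k\rho-p)=f^k(0)-p , \]
and extend $\varphi$ to $\RR$ by $\varphi(\theta)=\sup\{\varphi(u):u\in\Gamma,\ u\le\theta\}$. Then $\varphi$ is strictly increasing and $f(\varphi(\theta))=\varphi(\theta+\rho)$. Let $p_n/q_n$ be the convergents of $\rho$, and put $\theta_n=q_n\rho-p_n$ and $d_n=\varphi(\theta_n)$. The $n$-th renormalization at the critical value is
\[ \mathcal R^nf(y)=\frac{f^{q_n}(d_ny)-p_n}{d_n}. \]
If $\rho$ is a quadratic irrational, we fix an even $r$ and $\lambda\in(0,1)$ such that $\theta_{n+r}=\lambda\theta_n$ for all large $n$. Since $\theta_n,\theta_{n+1}$ generate $\Gamma$, we have $\lambda\Gamma=\Gamma$.

\paragraph{The main theorem and its consequences.}

\begin{theo}\label{th:main}
For every quadratic irrational $\rho$ there are $\tau_\rho>1$ and an increasing homeomorphism $\Phi_\rho$ of $\RR$, with $\Phi_\rho(\lambda\theta)=\Phi_\rho(\theta)/\tau_\rho$, such that for every $f\in\cF$ with rotation number $\rho$
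\[ \frac{\varphi(\lambda^n\theta)}{\varphi(\lambda^n)}\longrightarrow\Phi_\rho(\theta) \]
uniformly on compact sets.
\end{theo}

\begin{coro}\label{co:ren}
Along each residue class of $n$ modulo $r$, the maps $\mathcal R^nf$ converge uniformly on compact sets and the ratios $d_n/d_{n+1}$ converge. The limits do not depend on $f$.
\end{coro}

\begin{coro}\label{co:gold}
If $f\in\cF$ has the golden mean rotation number, then $d_n/d_{n+1}\to\tau$, where $\tau$ is the limit of the scaling factors of odd order $\ell$ as $\ell\to\infty$.
\end{coro}

Two steps of the proof hold for all rotation numbers of bounded type.

\begin{theo}\label{th:bounds}
If $f\in\cF$ has a rotation number of bounded type, then $\varphi$ is a homeomorphism. For every $M$ there is $C$ such that
\[ C^{-1}\varphi(t)\le\varphi(b)-\varphi(a)\le C\varphi(t) \]
whenever $t>0$ is small, $-Mt\le a<b\le Mt$ and $b-a\ge t/M$.
\end{theo}

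An increasing map $h$ with $h(0)=0$ is \emph{asymptotically linear} if $h(\mu y)/h(y)\to\mu$ as $y\to0$, for every real $\mu$. By monotonicity the convergence is then locally uniform in $\mu$.

\begin{theo}\label{th:same}
Let $f,g\in\cF$ have the same rotation number of bounded type. Suppose that their germs at the critical points differ by increasing $C^3$ changes of coordinates in the domain and in the range. Then the conjugacy which matches the critical values is asymptotically linear there.
\end{theo}

We obtain no rate of convergence and make no claim about smoothness of the conjugacy. Independence of the singularity is proved only for quadratic irrational rotation numbers.

\subsection{Basic properties of maps in $\cF$.}
Put $F=f^{-1}$. The \emph{depth} of a point $y$ near $0$ is $s=-\log|y|$. On each side of $0$ let $x(s)=|F(\pm e^{-s})-c|$. Definition~\ref{def:F} says that $Sx(s)=O(s^{-2})$. For two points on the same side put
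\[ m(s,t)=\frac{x'(s)x'(t)}{(x(s)-x(t))^2},\qquad b(s,t)=\log\big((s-t)^2m(s,t)\big). \]

\begin{lem}\label{le:germ}
For depths larger than any fixed $s_0>0$:
\begin{enumerate}
\item $|x''/x'|\le C/s$ and $|x'/x|\le C/s$;
\item $|m(s,t)-(s-t)^{-2}|\le C/s^2$ if $s/2\le t\le2s$;
\item $|s\,\partial_sb|\le C\min(1,|\log(s/t)|)$;
\item $\int_{|t-s|\ge d}m(s,t)\,dt\le C(1/d+1/s)$.
\end{enumerate}
\end{lem}
\begin{proof}
The function $N=x''/x'$ satisfies $N'=N^2/2+O(s^{-2})$. If $s|N(s)|$ were large, $N$ would blow up inside $[s/2,2s]$. Hence $|N|\le C/s$, and $x(s)\ge x(s)-x(2s)\ge s|x'(s)|/C$.

After affine normalization of the domain and the range, the restrictions of $x$ to $[s/2,2s]$ are bounded in $C^3$, with derivatives bounded away from zero. This gives 2. It also gives 3 for $s/2\le t\le 2s$, because $\partial_s\partial_tb=-2(m-(s-t)^{-2})$ and $\partial_sb$ vanishes on the diagonal. For other $t$, each term of
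\[ \partial_sb=N(s)+\frac2{s-t}-\frac{2x'(s)}{x(s)-x(t)} \]
is $O(1/s)$. The integral in 4 is at most $\sum_\pm|x'(s)|/|x(s)-x(s\pm d)|$.
\end{proof}

In particular $s^{-C}\le|x'(s)|\le C/s$ for large $s$. It follows that $f$ is Lipschitz and that $\cF$ is invariant under $C^3$ changes of coordinates. Note also that $SF$ is bounded from below.

\section{Real bounds}
In this section we prove Theorem~\ref{th:bounds}. Constants may depend on $f$.

\subsection{Distortion of cross-ratios.}
For disjoint intervals $I,J$, and for $J\subset W=(w_1,w_2)$, let
\[ L(I,J)=\int_I\!\int_J\frac{dx\,dy}{(x-y)^2},\qquad H(J,W)=\int_J\Big(\frac1{x-w_1}+\frac1{w_2-x}\Big)dx . \]

\begin{lem}\label{le:smooth}
Suppose that $F^j(W)$ contains no integer for $0\le j<k$, and that $\sum_{j<k}|F^j(W)|\le M$. Put $Z=F^k$. For disjoint $I,J\subset W$,
\[ H(ZJ,ZW)\le H(J,W)+CM,\qquad L(ZI,ZJ)\le L(I,J)+H(J,W)+CM . \]
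\end{lem}
\begin{proof}
Let $\mu_Z$ be the signed measure with density
\[ \frac{Z'(x)Z'(y)}{(Zx-Zy)^2}-\frac1{(x-y)^2}. \]
Since $SF$ is bounded from below, the density of $\mu_F$ is at least $-C$ for pairs in one component of $\RR\setminus\ZZ$. As $\mu_Z=\sum_{j<k}(F^j)^*\mu_F$, the negative part of $\mu_Z$ has mass at most $CM$ on $W\times W$. Integration in $y$ gives
\[ \mu_Z(J\times W)=H(J,W)-H(ZJ,ZW). \]
Both claims follow, the second because $\mu_Z(J\times I)\le\mu_Z(J\times W)+CM$.
\end{proof}

The next lemma describes one passage through the critical value. The logarithm in its estimates is what produces the bounds. Its mirror image holds as well.

\begin{lem}\label{le:sing}
Consider intervals in a fixed compact part of $(-1,1)$. Let $J=[u_1,u_2]$ with $u_1>0$ and $\log(u_2/u_1)\le\Lambda$, where $\Lambda\ge3$.
\begin{enumerate}
\item If $W=(w_1,w_2)\supset[0,u_2]$, then $H(FJ,F(0,w_2))\le H(J,W)+C\log\Lambda$.
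\item If $I$ is disjoint from $J$, then $L(FI,FJ)\le L(I\cap(0,1),J)+C\log\Lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{le:germ}, the functions $x$ and $x'$ vary by a factor at most $\Lambda^C$ over the depths within distance $1$ of those of $J$. In particular
\begin{equation}\label{eq:tail}
\int_{FJ}\frac{dx}{x-c}\le C\log\Lambda .
\end{equation}

For 1, let $J'=[u_2,u_2+a]$ with $a=\min(w_2-u_2,|J|)$. In the depth coordinate $J'$ has length at least $a/(2u_2)$, and $J$ has length at most $(1+\Lambda)|J|/u_2$. Hence $|FJ|/|FJ'|\le\Lambda^C|J|/a$. Since $\log(|J|/a)\le H(J,W)$, this and~(\ref{eq:tail}) give the claim.

For 2, the negative part of $I$ contributes at most~(\ref{eq:tail}). For the positive part use depth coordinates. On pairs with $|s-t|\le1$ the density of $\mu_F$ is bounded, and such pairs have bounded total area because $I$ and $J$ are disjoint. By item 4 of Lemma~\ref{le:germ}, the remaining pairs contribute at most
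\[ C\int_J\Big(\frac1{1+\mathrm{dist}(s,\partial J)}+\frac1s\Big)ds\le C\log\Lambda .\qedhere \]
\end{proof}

\subsection{Bounds with a logarithmic loss.}
Since $\rho$ is of bounded type, there is $\nu>0$ such that any $m$ consecutive points of an orbit of the rotation cut the circle into arcs of lengths between $\nu/m$ and $1/(\nu m)$.

We now describe intervals by their $\theta$-coordinates. The words \emph{size} and \emph{distance} refer to $\theta$, while lengths and the quantities $L$ and $H$ refer to $[\varphi(a),\varphi(b)]$. We write $U_k=U+k\rho$ and take $t>0$ small. Let
\[ \Lambda(t)=3+\sup_{t\le u\le1/4}\ \max_\pm\ \log\frac{\varphi(\pm2u)}{\varphi(\pm u)} . \]
Put $m(t)=\lfloor\nu/(10t)\rfloor$ and $P_t=\{p-k\rho:\ p\in\ZZ,\ 0<k<m(t)\}$. Points of $P_t\cup\ZZ$ are at least $10t$ apart.

\begin{lem}\label{le:space}
There is $N=N(\nu)$ with the following property. Let $U$ have size at most $t$ and distance at least $\varepsilon t$ from $P_t$, where $0<\varepsilon\le1$. If $W$ is the $Nt$-neighborhood of $U$, then $H(U,W)\le C_\varepsilon\log\Lambda(\varepsilon t)$.
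\end{lem}
\begin{proof}
The intervals $U_k$, $0\le k<m(t)$, are disjoint on the circle. Let $U_k$ be the one of least length. For a suitable $N$, the interval $W_k$ contains another of them on each side of $U_k$. Thus $H(U_k,W_k)\le2\log2$.

Pull this pair back to time $0$. The intervals $W_i$ have bounded multiplicity of intersection, so only boundedly many of them contain an integer. When the current outer interval contains an integer at a time $i\ge1$, cut it there and keep the part which contains $U_i$. The distance from this integer to $U_i$ is between $\varepsilon t$ and $Nt$, so Lemma~\ref{le:sing} applies with $\Lambda=C_\varepsilon\Lambda(\varepsilon t)$. Between such times use Lemma~\ref{le:smooth}.
\end{proof}

Applied to $U=[-t,t]$ at scale $2t$, the lemma gives, with $N_1=2N+1$,
\begin{equation}\label{eq:rev}
|\varphi(\pm N_1t)-\varphi(\pm t)|\ge\Lambda(t)^{-C}\big(\varphi(t)-\varphi(-t)\big).
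\end{equation}

\begin{lem}\label{le:box}
If the convex hull of $I\cup J$ has size at most $t$ and the gap between $I$ and $J$ has size at least $2\varepsilon t$, then $L(I,J)\le C_\varepsilon\log\Lambda(\varepsilon t)$.
\end{lem}
\begin{proof}
Let $W$ be the $Nt$-neighborhood of the hull. For every $k$, at most one point of $P_t$ is within distance $t$ of the hull of $I_k\cup J_k$. So one of $I_k,J_k$ has distance at least $\varepsilon t$ from $P_t$, and by Lemma~\ref{le:space}
\begin{equation}\label{eq:oneof}
\min\big(H(I_k,W_k),H(J_k,W_k)\big)\le C_\varepsilon\log\Lambda(\varepsilon t).
\end{equation}

Iterate until the first positive time when the gap contains an integer. This takes at most $C_\varepsilon/t$ steps. Let $k_1<\dots<k_l$ be the positive times, up to and including that one, when $W_k$ contains an integer. Then $l\le C_\varepsilon$. Put $k_0=0$. The pairs in $I_{k_i}\times J_{k_i}$ which have not been separated by an integer at any of the times $1,\dots,k_i$ form a product of two subintervals. Let $L_i$ be the value of $L$ on it. Then $L_0=L(I,J)$ and $L_l=0$.

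We claim that $L_{i-1}\le L_i+C_\varepsilon\log\Lambda(\varepsilon t)$. From time $k_{i-1}$ to time $k_i-1$, use Lemma~\ref{le:smooth} and~(\ref{eq:oneof}) with $k=k_i-1$. For the last step use item 2 of Lemma~\ref{le:sing}. It applies because one of $I_{k_i},J_{k_i}$ has distance at least $\varepsilon t$ from the integer. Summing over $i$ proves the lemma.
\end{proof}

\paragraph{Proof of Theorem~\ref{th:bounds}.}
If $K$ is the gap between $I$ and $J$, then
\begin{equation}\label{eq:gap}
\min(|I|,|J|)\le3e^{L(I,J)}|K| .
\end{equation}
Take $K=[-u/N_1,u/N_1]$ and let $I,J$ be the components of $[-2N_1u,2N_1u]\setminus K$. By~(\ref{eq:rev}), with $\Lambda=\Lambda(u/N_1)$ and for both signs,
\[ |K|\le\Lambda^C|\varphi(\pm u)|,\qquad |I|,|J|\ge\Lambda^{-C}|\varphi(\pm2u)| . \]
Lemma~\ref{le:box} now gives a constant $\varepsilon>0$ such that
\[ \Lambda(t)\le C\log\Lambda(\varepsilon t)\le\max\big(C',\sqrt{\Lambda(\varepsilon t)}\big). \]
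The first $C/t$ images of an interval of size $t$ cover the circle, and $f$ is Lipschitz. Therefore $\Lambda(t)\le C/t$. Iterating $k$ times,
\[ \Lambda(t)\le\max\big(C',(C\varepsilon^{-k}/t)^{2^{-k}}\big), \]
and letting $k\to\infty$ shows that $\Lambda$ is bounded.

The upper estimate of the theorem follows from this and~(\ref{eq:rev}). For the lower one, let $M\ge1$ and apply~(\ref{eq:gap}), Lemma~\ref{le:box} and~(\ref{eq:rev}) to $K=[a,b]$ and the components of $[-N_1Mt,N_1Mt]\setminus K$.

Suppose that $\varphi$ has a jump at $\theta$. The set of jumps is invariant under $\Gamma$, so we may assume that $\theta$ lies in no $P_t$. If for every small $t$ some point of $P_t$ were within distance $t$ of $\theta$, the separation of $P_t$ would force it to be always the same point, namely $\theta$. So Lemma~\ref{le:space} applies to $U=[\theta-t/2,\theta+t/2]$ with $\varepsilon=1/2$ for arbitrarily small $t$. The lengths of the components of $W\setminus U$ tend to $0$ and the length of $U$ does not. This contradicts the bound on $H(U,W)$. \qed

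\subsection{The Schwarzian derivative of long compositions.}
Let $\eta(y)=\pi^2/(2\sin^2\pi y)$. Note that $\eta(y)\ge1/(2y^2)$.

\begin{lem}\label{le:schw}
Let $W$ have size at most $Mt$, let $1\le k\le M/t$, and suppose that $F^j(W)$ contains no integer for $0\le j<k$. For $y\in W$ let $d$ be the Euclidean distance from $y$ to $\partial W$. Put $y_j=F^j(y)$ and $E(y)=\sum_{j<k}\eta(y_j)(y_j')^2$. Then
\[ \Big|\frac{y_k''}{y_k'}\Big|\le\frac Cd,\qquad \frac1{2y^2}\le E\le\frac C{d^2},\qquad|E'|\le\frac C{d^3},\qquad SF^k=E+\frac{o(1)}{d^2}, \]
where $C$ depends on $M$, and $o(1)\to0$ uniformly as $t\to0$.
\end{lem}
\begin{proof}
The lengths of the intervals $F^j(W)$ have bounded sum. By Theorem~\ref{th:bounds} their maximum tends to $0$. Since $SF$ is bounded from below, the maps $f^j$ on $F^j(W)$ decrease cross-ratios by at most a bounded factor. By the real Koebe principle~\cite[Section IV.3]{dMvS}, each $F^j$ has bounded distortion on $[y-3d/4,y+3d/4]$. Hence
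\[ y_j'\le\frac Cd\,\mathrm{dist}(y_j,\partial F^jW),\qquad\sum_j(y_j')^2=\frac{o(1)}{d^2}. \]
Thus $SF^j\ge-C/d^2$, and the Riccati argument of Lemma~\ref{le:germ} gives $|y_j''/y_j'|\le C/d$. So every term of $E$ has logarithmic derivative $O(1/d)$, and $|E'|\le CE/d$.

For every $\varepsilon$ we have $|SF-\eta|\le\varepsilon\eta+C_\varepsilon$. Therefore
\[ |SF^k-E|\le\varepsilon E+C_\varepsilon\,o(1)/d^2 . \]
Since $SF^k\le(y_k''/y_k')'$, the integral of $SF^k$ over $[y-d/2,y+d/2]$ is at most $C/d$. With $\varepsilon=1/2$ this yields $E\le C/d^2$, and the remaining claims follow.
\end{proof}

\section{Maps with equivalent singularities}
A \emph{projective circle} is a $C^3$ circle with an atlas whose transition maps are M\"obius. The sign of the Schwarzian derivative is well defined on it. This section contains the proof of the following comparison theorem.

\begin{theo}\label{th:comp}
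Let $f,g\in\cF$ act on projective circles with negative Schwarzian derivative off their critical points. Let both be topologically conjugate to the same irrational rotation. Suppose that in projective charts centered at the critical points and the critical values $g^{-1}=\kappa\circ f^{-1}$ near $0$, where $\kappa'$ is positive and Lipschitz and $S\kappa(x)=O(1/|x|)$. Then the conjugacy $h_0$ from $f$ to $g$ with $h_0(0)=0$ is asymptotically linear.
\end{theo}

\subsection{The energy of a diffeomorphism.}
Identify a projective circle with $\RR/\ZZ$ and let $l_0=\pi^2/\sin^2\pi(x-y)$. Near the diagonal there is a well-defined density $l_1$ which equals $(x-y)^{-2}$ in projective charts. The function $\zeta=-\frac12\log(l_1/l_0)$ is $C^2$, vanishes with its gradient on the diagonal, and satisfies $\zeta_{xy}=l_1-l_0$. Put
\[ l=l_0+(\chi\zeta)_{xy}, \]
where $\chi$ is a cut-off function of $x-y$ equal to $1$ near $0$. The last term stays bounded as $\chi$ is rescaled to a smaller support, so we can arrange that $l>0$. Near the diagonal $l=l_1$. We fix such densities $l_f$ and $l_g$ on our two circles.

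Let $l,\tilde l$ be any two of them, and let $\psi$ be an absolutely continuous homeomorphism which is a $C^3$ diffeomorphism near $x$. Then
\begin{equation}\label{eq:marg}
\int(\psi^*\tilde l-l)(x,y)\,dy=0 .
\end{equation}
Indeed, the integrand is the $y$-derivative of the continuous periodic function
\[ \partial_x\Big(\log\frac{\sin\pi(\psi x-\psi y)}{\sin\pi(x-y)}+(\tilde\chi\tilde\zeta)(\psi x,\psi y)-(\chi\zeta)(x,y)\Big). \]

For a diffeomorphism $h$ between the circles with positive Lipschitz derivative, put $r_h=h^*l_g/l_f$ and
\[ K(h)=\iint(r_h-1-\log r_h)\,l_f\ \ge0 . \]
This is finite, since $\log r_h=O(|x-y|)$. Suppose that $h$ is $C^3$ off one point and $l_f\log r_h$ is integrable. Then by~(\ref{eq:marg})
\begin{equation}\label{eq:K}
K(h)=-\iint l_f\log r_h .
\end{equation}

\begin{lem}\label{le:dense}
Let $h(0)=0$ and let $A$ be a finite set. There are $C^3$ diffeomorphisms which agree with $h$ on $A$, equal the identity near $0$, and have energy arbitrarily close to $K(h)$.
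\end{lem}
\begin{proof}
By dominated convergence, $K$ is continuous under $C^1$ convergence with bounded Lipschitz constants of the derivatives. So we may assume that $h$ is $C^3$ and that $h(y)=ay$ near $0$.

Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For large $T$ let $\psi(y)=ya^{-\chi(s/T)}$, where $s$ is the depth of $y$. These maps are uniformly bi-Lipschitz, and $h\circ\psi$ is the identity near $0$. Put $u=\log(\psi^*l_f/l_f)$, which is bounded. For points near $0$ of depths $s,t$, we have $|u|\le C|s-t|/T$ on the same side and $|u|\le C(1+|s-t|)/T$ on opposite sides. Also $u=0$ if $s,t<T$ or $s,t>2T$. In depth coordinates $l_f$ equals $1/(4\sinh^2\frac{s-t}2)$ or $1/(4\cosh^2\frac{s-t}2)$, respectively. Therefore $\iint u^2\,l_f=O(1/T)$.

Since $\log r_{h\circ\psi}=u+(\log r_h)\circ\psi$, we get $\log r_{h\circ\psi}\to\log r_h$ in $L^2(l_f)$, with a uniform bound. Hence $K(h\circ\psi)\to K(h)$.
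\end{proof}

\subsection{Dissipation.}
Fix a large $R$, and call a point \emph{deep} if its depth exceeds $R$. On each side of $0$ we write $h(s)$ for the depth of the image of the point of depth $s$, and $V(s)=h(s)-s$. For a pair of deep points put $d=s-t$ and $e=h(s)-h(t)$. Let
\[ k(d)=\frac1{4\sinh^2(d/2)},\qquad\tilde k(d)=\frac1{4\cosh^2(d/2)} . \]
Define
\[
\Psi_0(d,e)=\begin{cases}
k(d)\log\dfrac{k(e)}{k(d)}+\dfrac2{d^2}\log\dfrac ed&\text{on the same side,}\\[3mm]
\tilde k(d)\log\dfrac{\tilde k(e)}{\tilde k(d)}&\text{on opposite sides.}
\end{cases}
\]
The second derivative of $\Psi_0$ in $e$ is $2k(d)k(e)-2d^{-2}e^{-2}$ in the first case and $-2\tilde k(d)\tilde k(e)$ in the second. Both are negative. Hence
\[ \dd(d,e)=(e-d)\,\partial_e\Psi_0(d,d)-\Psi_0(d,e) \]
is convex in $e$ and positive for $e\ne d$. The \emph{dissipation} $\cD=\cD(h)$ is the integral of $\dd\,ds\,dt$ over all pairs of deep points.

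We have $u^{-2}-k(u)\ge C_0^{-1}(1+u^2)^{-1}$. So on the same side, for $d,e>0$,
\begin{equation}\label{eq:low1}
C_0\,\dd\ge\frac{e/d-1-\log(e/d)}{1+d^2},
\end{equation}
\begin{equation}\label{eq:low2}
C_0\,\dd\ge\frac{\min(e,e^2)}{d^2}\qquad\text{if }d\le1,\ e\ge2d .
\end{equation}

Let $f_a$ be $f$ precomposed with the time-$a$ map of a smooth, non-negative, non-zero vector field supported away from the critical point. Define $g_{a'}$ in the same way. For small $a,a'$ these maps still have negative Schwarzian derivative.

\begin{prop}\label{pr:diss}
There are $R$ and $C$ with the following property. Let $a,a'$ be small, and let $h$ be a $C^3$ diffeomorphism which is the identity near $0$ and is sufficiently close to $h_0$ in the uniform norm. Then $\hat h=g_{a'}^{-1}\circ h\circ f_a$ has positive Lipschitz derivative, and
\[ K(\hat h)-K(h)\le C-\tfrac12\cD(h). \]
\end{prop}

\begin{proof}
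We omit $a$ and $a'$, in which all estimates are uniform. We first choose a small $\varepsilon$, and then $R\ge1/\varepsilon$ such that $h(s)\ge1/\varepsilon$ for $s\ge R$. Constants $C_0$ do not depend on $\varepsilon$ or $R$, while constants $C$ may. No constant depends on $h$.

\medskip\noindent\emph{Step 1. A formula for the change of energy.}
Near the critical point $\hat h=\kappa$. There
\[ |\log r_{\hat h}|\le C\frac{(x-y)^2}{\max(|x|,|y|)} . \]
This follows from the Lipschitz condition if $2|x-y|\ge\max(|x|,|y|)$, and from the bound on $S\kappa$ otherwise. So~(\ref{eq:K}) holds for $h$ and for $\hat h$.

On each circle with $0$ removed choose a coordinate which near $0$ is the depth, up to sign. In it, let $k_f$ be the density of $l_f$ and $m_f$ the density of $(f^{-1})^*l_f$. Define $k_g,m_g$ likewise. The last estimate also shows that
\begin{equation}\label{eq:equiv}
\iint_{\text{deep}\times\text{deep}}m_f\,\Big|\log\frac{m_g}{m_f}\Big|\le C .
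\end{equation}
Change variables by $f^{-1}$ in formula~(\ref{eq:K}) for $\hat h$. The terms of $K(\hat h)-K(h)$ which contain the derivative of $h$ are
\[ \iint(k_f-m_f)\big(\log h'(x)+\log h'(y)\big). \]
In the new coordinates $\log h'$ has compact support, so this integral converges absolutely. It vanishes by~(\ref{eq:marg}). Thus
\[ K(\hat h)-K(h)=\iint\Psi,\qquad\Psi=k_f\log\frac{k_g\circ h}{k_f}-m_f\log\frac{m_g\circ h}{m_f}, \]
where $\circ\,h$ means that $h$ is substituted in both arguments.

\medskip\noindent\emph{Step 2. The dissipation controls $V$.}
By~(\ref{eq:low1}) and the Cauchy--Schwarz inequality, on each side there is $d\in[1,2]$ such that for all $s$
\[ \int_R^s|V(u+d)-V(u)|\,du\le C_0\big(\sqrt{s\cD}+\cD\big). \]
This bounds the difference between the averages of $V$ over $[s,s+d]$ and $[R,R+d]$. Since $h$ is increasing, $V(s)$ lies between its averages over $[s-d,s]$ and $[s,s+d]$, up to an error $2$. Hence
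\begin{equation}\label{eq:V}
|V(s)|\le C+C_0\big(\sqrt{s\cD}+\cD\big).
\end{equation}
In particular $h(s)\ge s/2$ for $s\ge C+C_0\cD$, so that
\begin{equation}\label{eq:h2}
\int_R^\infty\frac{ds}{h(s)^2}\le C+C_0\varepsilon\cD .
\end{equation}
On any fixed range of depths $V$ is bounded, because $h$ is close to $h_0$. Using~(\ref{eq:V}) only beyond a large depth, we obtain for any prescribed $\varepsilon'>0$
\begin{equation}\label{eq:lin}
\int_R^\infty\frac{|V(s)|\,ds}{1+(s-R)^2}\le C_{\varepsilon'}+\varepsilon'\cD .
\end{equation}
Put $D=3+\cD$ and $\omega(s)=|\log(h(s)/s)|$. By~(\ref{eq:V}), $\omega\le C\log D$ for $s\le CD$, and $\omega\le C\sqrt{D/s}$ for larger $s$. If $\Omega_i$ is the supremum of $\omega$ on $[2^iR,2^{i+2}R]$, then
\begin{equation}\label{eq:om}
\int_R^\infty\omega\,\frac{ds}s+\sum_{i\ge0}\Omega_i(1+\Omega_i)\log(2^iR)\le C\log^4D .
\end{equation}
Call a quantity \emph{negligible} if it is at most $C\log^4D+C_0\varepsilon\cD$. It is enough to prove that $\iint\Psi+\cD$ is negligible.

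\medskip\noindent\emph{Step 3. Pairs which are not both deep.}
Suppose first that neither depth exceeds $2R$. Away from the diagonal $\Psi$ is bounded, since $h$ is close to $h_0$. Near the diagonal write
\[ \Psi=(m_f-k_f)\log\frac{k_f}{k_g\circ h}+m_f\log\frac{m_f}{k_f}-m_f\log\frac{m_g\circ h}{k_g\circ h}. \]
The inverse maps have positive Schwarzian derivative, so $0\le m-k\le C$ near the diagonal for both maps. Thus the last term is non-positive and the middle one is bounded. The first is at most $C(1+|\log|x-y||)$. So the integral of $\Psi$ over these pairs is at most $C$.

If one point is not deep and the other has depth $s>2R$, then $k_f,k_g$ are comparable to $e^{-s}$, and $m_f,m_g$ to $|x'(s)|$. Hence
\[ |\Psi|\le Ce^{-s}(1+|V(s)|)+C|x'(s)|(1+\omega(s)). \]
The integral is negligible by~(\ref{eq:lin}) and~(\ref{eq:om}).

\medskip\noindent\emph{Step 4. The main term.}
On deep pairs $k_f$ and $k_g$ equal $k(d)$ or $\tilde k(d)$. We have $\partial_e\Psi_0(d,d)=w'(d)$, where $w=k-d^{-2}$ or $w=\tilde k$. In both cases $w$ is even, $w'$ is integrable, and $|w|\le C_0/(1+d^2)$. Now $e-d=V(s)-V(t)$, the function $V$ vanishes at large depths, and $\int_R^\infty w'(s-t)\,dt=w(s-R)$. By~(\ref{eq:lin}), $\iint\Psi_0+\cD$ is negligible. It remains to estimate $\Psi-\Psi_0$ on deep pairs.

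\medskip\noindent\emph{Step 5. Opposite sides.}
Here $\Psi-\Psi_0=-m_f\log(m_g\circ h/m_f)$, and $m=x_+'(s)x_-'(t)/(x_+(s)+x_-(t))^2$ for either map. By Lemma~\ref{le:germ},
\[ |\partial_s\log m_g|\le C_0/s,\qquad\int m_f\,dt\le C_0/s, \]
and similarly with $s$ and $t$ exchanged. So $|\log(m_g\circ h/m_g)|\le C_0(\omega(s)+\omega(t))$, and the integral is negligible by~(\ref{eq:equiv}) and~(\ref{eq:om}).

\medskip\noindent\emph{Step 6. The same side.}
By symmetry let $s<t$, and now take $d=t-s$ and $e=h(t)-h(s)$. Let $b$ be the function of Lemma~\ref{le:germ} for the map $g$. Then
\[ \Psi-\Psi_0=-m_f\log\frac{m_g}{m_f}-m_f\,(b\circ h-b)+2(m_f-d^{-2})\log\frac ed . \]
The first term is covered by~(\ref{eq:equiv}).

For the second put $\delta=\log(t/s)$ and $\delta_h=\log(h(t)/h(s))$. Item 3 of Lemma~\ref{le:germ} gives
\[ |b|\le C_0\min(\delta,\delta^2),\qquad|b\circ h-b|\le C_0\min(1,\delta+\delta_h)\,(\omega(s)+\omega(t)). \]
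There are three ranges.
\begin{itemize}
\item Let $d\le1$. Then $m_f|b|\le C_0/s^2$. Also $\delta_h\le e/h(s)$. So $m_f|b\circ h|\le C_0/h(s)^2$ if $e\le2d$, and $m_f|b\circ h|\le C_0\varepsilon\dd$ otherwise, by~(\ref{eq:low2}). Use~(\ref{eq:h2}).
\item Let $1\le d\le s$. For fixed $d$, the integral of $\delta+\delta_h$ over such $s\in[2^iR,2^{i+1}R]$ is at most $C_0d(1+\Omega_i)$, because $h$ is monotone. As $m_f\le C_0d^{-2}$, this block contributes at most $C_0\Omega_i(1+\Omega_i)\log(2^iR)$. Use~(\ref{eq:om}).
\item Let $t\ge2s$. By item 4 of Lemma~\ref{le:germ} the contribution is at most $C_0\int\omega\,ds/s$.
\end{itemize}

For the third term put $\mu=|m_f-d^{-2}|$. Then $\mu\le C_0/t^2$ for $s\ge t/2$, and $\int_R^t\mu\,ds\le C_0/t$. By~(\ref{eq:V}), $|e-d|\le Y(t):=C(\sqrt{tD}+D)$. Again there are three ranges.
\begin{itemize}
\item Let $|e-d|\le d/2$. Then $|\log(e/d)|\le2\min(1,Y(t)/d)$. The contribution is at most
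\[ C\int_R^\infty\min\Big(1,\frac{Y(t)\log t}t\Big)\frac{dt}t\le C\log D . \]
\item Let $|e-d|>d/2$ and $d\le\varepsilon t$. By~(\ref{eq:low1}), $\mu|\log(e/d)|\le C_0(1+d^2)t^{-2}\dd\le C_0\varepsilon\dd$.
\item Let $|e-d|>d/2$ and $d>\varepsilon t$. Then $d>1$ and $t\le CD$. With $e_1(t)=h(t)-h(t-1)\le e$ we have
\[ |\log(e/d)|\le C\log D+\log^+\frac1{4e_1(t)} . \]
Applying~(\ref{eq:low1}) to the pairs $(t-d',t)$ with $1/2\le d'\le1$, we see that the integral of the last term in $t$ is at most $C_0\cD$. So the contribution is at most $C\log^2D+C_0\cD/R$.
\end{itemize}
All of these are negligible, and the proposition follows.
\end{proof}

\paragraph{Proof of Theorem~\ref{th:comp}.}
Since $f$ is minimal, for $a>0$ some iterate of $f_a$ is everywhere larger than the same iterate of $f$. The rotation number $\rho$ is irrational, so the rotation number of $f_a$ is larger than $\rho$. For $a<0$ it is smaller. Hence, for reduced fractions $p/q\to\rho$, there are $a,a'\to0$ with $f_a^q(0)=g_{a'}^q(0)=p$.

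Consider all diffeomorphisms $h$ with positive Lipschitz derivative which satisfy $h(f_a^j(0))=g_{a'}^j(0)$ for every $j$. They exist, because the two periodic orbits have the same order. They converge uniformly to $h_0$ as $q\to\infty$, because the orbits of $f$ and $g$ are dense. By Lemma~\ref{le:dense} we can choose one which is $C^3$, equals the identity near $0$, and has energy within $1$ of the infimum over this family. Its pull-back $\hat h$ belongs to the same family. So $K(\hat h)-K(h)\ge-1$, and Proposition~\ref{pr:diss} gives $\cD(h)\le C$. By Fatou's lemma, $\cD(h_0)<\infty$.

Let $s_n\to\infty$, and let $V_\pm$ be the function $V$ of $h_0$ on the two sides. Since $\cD(h_0)$ is finite, the differences $V_\pm(s_n+u)-V_\pm(s_n+u')$ tend to $0$ in measure on bounded sets, for all choices of signs. So there are constants $c_n$ such that $h_0(s_n+u)-c_n\to u$ in measure on both sides. These functions are monotone, so they converge pointwise. This is asymptotic linearity. \qed

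\section{Limit maps}
We now prove Theorems~\ref{th:same} and~\ref{th:main}. For $\theta=k\rho-p$ with $k>0$ put $j(\theta)=k$ and $Z_\theta=f^{-k}+p$, and extend $j$ additively to $\Gamma$. Then $Z_\theta(\varphi(u))=\varphi(u-\theta)$, and $Z_\theta$ is smooth except at the points $\varphi(u)$ with $0\le j(u)<j(\theta)$.

\subsection{Return maps.}\label{ss:ret}
Let $\rho$ be of bounded type, and let $\alpha=\theta_n>0$ and $\beta=\theta_{n+1}<0$. In terms of $\theta$, the map $Z_\alpha$ is smooth on $(0,\alpha-\theta_{n-1})\supset(0,\alpha-\beta]$, and $Z_\beta$ is smooth on $(\beta-\alpha,0)\cup(0,\alpha)$.

Choose $\xi\in\Gamma$ in the middle third of $(-\beta,\alpha)$. Glue the ends of $[\varphi(\xi-\alpha),\varphi(\xi)]$ by the germ of $Z_\alpha$ at $\varphi(\xi)$. On this $C^3$ circle, the inverse of the first return map of $f$ is
\[ \hat F=\begin{cases}Z_\beta&\text{on }[\varphi(\xi-\alpha),\varphi(\xi+\beta)],\\ Z_\alpha\circ Z_\beta=Z_\beta\circ Z_\alpha&\text{on }[\varphi(\xi+\beta),\varphi(\xi)].\end{cases} \]
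The commutation relation shows that $\hat F$ is smooth at both junctions. Its only singular point is $0$, where it equals $F$ followed by a $C^3$ diffeomorphism. So the return map $\hat F^{-1}$ belongs to $\cF$, and its rotation number is $\beta/\alpha$ modulo $1$.

By Theorem~\ref{th:bounds} and Lemma~\ref{le:schw}, for large $n$ the maps $Z_\alpha$ and $Z_\beta$ have positive Schwarzian derivative at all non-zero points where they were used. Let $Q=\chi\cdot SZ_\alpha$, where $0\le\chi\le1$ equals $1$ near $\varphi(\xi)$ and has small support. The local solutions $\psi$ of $S\psi=Q$ are compatible with the gluing, so they make the circle projective. The original coordinate is a projective chart at the critical point and at the critical value.

In this structure the Schwarzian derivative of $\hat F$ is $S\hat F+(Q\circ\hat F)(\hat F')^2-Q$. It is positive, because $S\hat F>SZ_\alpha\ge Q\ge0$ on the support of $Q$. So the return map has negative Schwarzian derivative.

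\paragraph{Proof of Theorem~\ref{th:same}.}
After a $C^3$ conjugacy of $g$, we may assume that the germs differ only by a change of coordinate in the domain. By Theorem~\ref{th:bounds}, Theorem~\ref{th:comp} applies to the return maps of $f$ and $g$ for the same large $n$. \qed

\subsection{Self-similarity.}
From now on $\rho$ is a quadratic irrational. Put $\varphi_n(\theta)=\varphi(\lambda^n\theta)/\varphi(\lambda^n)$, and fix $\alpha,\beta,\xi$ as above, with large index. By Theorem~\ref{th:bounds}, every sequence of indices has a subsequence along which $\varphi_n$ converges on $\Gamma$ to a strictly increasing function $\Phi$. We call $\Phi$ a \emph{limit} of $f$.

\begin{lem}\label{le:self}
Every limit satisfies $\Phi(\lambda\theta)=e^{-T}\Phi(\theta)$ for some $T>0$.
\end{lem}
\begin{proof}
The return maps built from $(\alpha,\beta,\xi)$ and from $(\lambda\alpha,\lambda\beta,\lambda\xi)$ are conjugate by $h(y)=\varphi(\lambda\varphi^{-1}(y))$. Their germs differ by a $C^3$ change of coordinate in the domain. By Theorem~\ref{th:comp}, $h$ is asymptotically linear. With $y_n=\varphi(\lambda^n)$,
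\[ \frac{\varphi_n(\lambda\theta)}{\varphi_n(\lambda)}=\frac{h(\varphi_n(\theta)y_n)}{h(y_n)}=\varphi_n(\theta)+o(1). \]
Take $e^{-T}=\Phi(\lambda)$.
\end{proof}

Multiplication by $\lambda$ acts on $\Gamma$ with eigenvalues $\lambda$ and $1/\lambda$. Therefore $j_*(\theta)=\lim\lambda^nj(\lambda^n\theta)$ exists and is a non-zero multiple of the Galois conjugate of $\theta$. It satisfies $j_*(\lambda\theta)=j_*(\theta)/\lambda$, and is positive on $\alpha$ and $\beta$. If $j_*(\theta)>0$, the set
\[ \Sigma_\theta=\{u\in\Gamma:\ 0\le j_*(u)<j_*(\theta)\} \]
is discrete in $\RR$. On any bounded set and for large $n$, the singular points of $Z_{\lambda^n\theta}$ are the points $\varphi(\lambda^nu)$ with $u\in\Sigma_\theta$.

Rescale the maps $Z_{\lambda^n\theta}$ by $\varphi(\lambda^n)$. By Theorem~\ref{th:bounds} and Lemma~\ref{le:schw}, along a further subsequence they converge in $C^3$ on compact subsets of $\RR\setminus\Phi(\Sigma_\theta)$. The limits $F_\theta$ are local diffeomorphisms with positive, locally Lipschitz Schwarzian derivative. They satisfy
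\[ F_\theta(\Phi(u))=\Phi(u-\theta)\qquad(u\in\Gamma\setminus\Sigma_\theta), \]
and $F_\theta\circ F_{\theta'}=F_{\theta+\theta'}$ wherever the left-hand side is defined. We do not yet know that they are continuous at their singular points.

Put $P_\pm(s)=F_\beta(\pm e^{-s})$ for large $s$.

\begin{lem}\label{le:P}
$SP_\pm(s)=O(s^{-2})$ and $P_\pm''/P_\pm'=O(1/s)$.
\end{lem}
\begin{proof}
Near $0$, the map $Z_{\lambda^n\beta}$ is $F$ followed, up to a translation, by an iterate $F^k$. This iterate is smooth on $W=F\big((\varphi(\lambda^n(\beta-\alpha)),\varphi(\lambda^n\alpha))\big)$, which contains $c$. Consider the point of depth $\sigma=s-\log\varphi(\lambda^n)$. By Lemma~\ref{le:germ}, its image under $F$ is at Euclidean distance at least $s|x'(\sigma)|/C$ from both ends of $W$, for large $s$. Lemma~\ref{le:schw} gives $|SF^k|\,x'(\sigma)^2\le C/s^2$ at this image. Also $|Sx(\sigma)|\le C/s^2$. The first claim follows in the limit, and the second follows from the first as in Lemma~\ref{le:germ}.
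\end{proof}

\subsection{The parabolic map.}

\begin{prop}\label{pr:par}
The function $\Phi$ extends to a homeomorphism of $\RR$. Put $x_0=\Phi(-\beta)$. There is $A>0$ such that, for both signs,
\[ P_\pm(s)-x_0=\pm As^{-1/2}\big(1+O(s^{-1/2})\big), \]
\[ P_\pm'(s)=\mp\tfrac12As^{-3/2}\big(1+O(s^{-1/2})\big),\qquad SP_\pm(s)=\frac3{8s^2}+O(s^{-5/2}). \]
\end{prop}
\begin{proof}
Let $x_\pm=\lim_{s\to\infty}P_\pm(s)$, so that $x_-\le x_0\le x_+$. The element $\gamma=\beta-\beta/\lambda$ has $j_*(\gamma)>0$, and $-\beta/\lambda\notin\Sigma_\gamma$. By Lemma~\ref{le:self}, the map $x\mapsto F_\gamma(e^Tx)$ is therefore a diffeomorphism on a neighborhood of $[x_-,x_+]$. For small $u\in\Gamma$ it takes $\Phi(\lambda u-\beta)$ to $\Phi(u-\beta)$. Its inverse $G$ has negative, locally Lipschitz Schwarzian derivative and satisfies
\begin{equation}\label{eq:abel}
P_\pm(s+T)=G(P_\pm(s))
\end{equation}
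for all large $s$ with $\pm e^{-s}\in\Phi(\Gamma)$. The set of such $s$ is invariant under $s\mapsto s+T$. Hence $G$ fixes $x_\pm$, and by Lemma~\ref{le:P}
\[ G'(x_\pm)=\lim\frac{P_\pm(s+2T)-P_\pm(s+T)}{P_\pm(s+T)-P_\pm(s)}=1 . \]
The function $(G')^{-1/2}$ is strictly convex. If $x_-<x_+$, then $G'>1$ between these two fixed points, which is impossible. So $x_-=x_+=x_0$, and $F_\beta$ is continuous at $0$.

The construction of Section~\ref{ss:ret} can now be carried out with $\Phi,F_\alpha,F_\beta$ in place of $\varphi,Z_\alpha,Z_\beta$. By Lemma~\ref{le:P} it produces a map $f_\Phi\in\cF$ of a projective circle, with negative Schwarzian derivative and rotation number $\beta/\alpha$. The orbit of $0$ under $f_\Phi$ is $\Phi(\Gamma\cap[\xi-\alpha,\xi])$. It is dense by Theorem~\ref{th:bounds}. By Lemma~\ref{le:self}, $\Phi(\Gamma)$ is dense in $\RR$. So $\Phi$ extends to a homeomorphism, and~(\ref{eq:abel}) holds for all large $s$.

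Orbits of $G$ converge to $x_0$ from both sides, so $G''(x_0)=0$. With $SG(x_0)=-6a<0$ we get
\[ G(x_0+z)=x_0+z-az^3+O(z^4). \]
For $z(s)=|P_\pm(s)-x_0|$ this gives $z(s+T)^{-2}-z(s)^{-2}=2a+O(z(s))$. The first formula follows, with $A^2=T/(2a)$. The second follows from
\[ Tz'(s)=(z(s+T)-z(s))(1+O(1/s)). \]
Finally, take the Schwarzian derivative of~(\ref{eq:abel}) and use $SP_\pm\to0$:
\[ SP_\pm(s)=-\sum_{i\ge0}SG\big(P_\pm(s+iT)\big)\,P_\pm'(s+iT)^2=\frac{3T}4\sum_{i\ge0}\frac{1+O(s^{-1/2})}{(s+iT)^3}. \]
This is the third formula.
\end{proof}

\paragraph{Proof of Theorem~\ref{th:main}.}
Let $\Phi$ and $\tilde\Phi$ be limits of two maps in $\cF$ with rotation number $\rho$. The two maps may coincide. Use the same $\alpha,\beta,\xi$ for both. The germs of $f_\Phi^{-1}$ and $f_{\tilde\Phi}^{-1}$ at $0$ differ by $\kappa=\tilde P_\pm\circ P_\pm^{-1}$. By Proposition~\ref{pr:par}, with $z=|x-x_0|$ and on both sides of $x_0$,
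\[ \kappa'(x)=\tilde A/A+O(z),\qquad S\kappa(x)=O(1/z). \]
By the first estimate, each small dyadic range of $z$ contains a point where $N=\kappa''/\kappa'$ is bounded. By the second, $N'=N^2/2+O(1/z)$, so $N$ is bounded throughout. Thus $\kappa'$ is Lipschitz.

Theorem~\ref{th:comp} shows that $h=\tilde\Phi\circ\Phi^{-1}$ is asymptotically linear. By Lemma~\ref{le:self},
\[ \tilde\Phi(\theta)=\frac{\tilde\Phi(\lambda^n\theta)}{\tilde\Phi(\lambda^n)}=\frac{h(e^{-nT}\Phi(\theta))}{h(e^{-nT})}\longrightarrow\Phi(\theta). \]
So there is only one limit, $\Phi_\rho$, and we put $\tau_\rho=e^T$. The functions $\varphi_n$ are monotone and $\Phi_\rho$ is continuous, so the convergence is uniform on compact sets. \qed

\paragraph{Proof of Corollary~\ref{co:ren}.}
Let $n=n_0+ir$ with $n_0$ large. Then $\mathcal R^nf$ is the translation by $\theta_{n_0}$ conjugated by $\varphi_i/\varphi_i(\theta_{n_0})$. Also $d_n/d_{n+1}=\varphi_i(\theta_{n_0})/\varphi_i(\theta_{n_0+1})$. Apply Theorem~\ref{th:main}. \qed

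\subsection{The golden mean.}
The following is contained in Theorem 1, Corollary 1.1 and Definition 1.4 of~\cite{LS}.

\begin{fact}
The golden mean scaling factors of odd order $\ell$, measured at the critical value, converge to some $\tau<-1$ as $\ell\to\infty$. There are $x_0<0$ and an increasing continuous map $\psi$ on an interval $[x_0,R')$, $R'>x_0/\tau$, which is a real-analytic diffeomorphism in the interior and has $\psi(x_0)=0$ and $\psi(0)=1$. With $\psi_k(x)=\tau^{-k}\psi(\tau^kx)$:
\begin{enumerate}
\item $\psi$ on $[x_0,x_0/\tau]$ and $\psi_{-1}$ on $[x_0/\tau,\tau x_0]$ define a homeomorphism $\mathcal H$ of the circle $[x_0,\tau x_0]/(x_0\sim\tau x_0)$ with the golden mean rotation number;
\item $\psi_1=\psi_{-1}\circ\psi$ on $[x_0/\tau^2,x_0/\tau]$;
\item $\psi$ extends to a holomorphic covering of a punctured disk about $0$ by a topological disk.
\end{enumerate}
\end{fact}

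\paragraph{Proof of Corollary~\ref{co:gold}.}
Near the identified endpoints use $\mathcal H^{-1}$, which takes values near $x_0/\tau$, as a chart. Then $\mathcal H$ is an analytic diffeomorphism off this one point, and its critical value is $0$. By item 3, the map $s\mapsto\psi^{-1}(e^{-s})$ is univalent in a right half-plane. By the Kraus--Nehari inequality its Schwarzian derivative is $O(s^{-2})$. The same holds for $\psi_{-1}$ by rescaling. The chart differs from the original coordinate on each side by a map which is smooth up to the endpoint. So $\mathcal H\in\cF$.

By item 2, the first return map of $\mathcal H$ to $[x_0,x_0/\tau]$ is $\mathcal H$ rescaled by $1/\tau$. Hence the successive closest returns of $0$ are the points $\psi_k(0)=\tau^{-k}$, and $d_n/d_{n+1}=\tau$ for $\mathcal H$. By Corollary~\ref{co:ren}, $d_n/d_{n+1}\to\tau$ for every map in $\cF$ with this rotation number. \qed

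\end{document}
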